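\documentclass[a4paper,12pt,twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\Lg}{\mathfrak{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Lie}{\mathrm{Lie}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[The Oka principle for harmonic maps]{The Oka principle for harmonic maps into compact Lie groups and symmetric spaces}
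\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Runge approximation and jet interpolation for harmonic maps from an open Riemann surface into a compact Lie group or a simply connected compact symmetric space, and we show that the space of such maps is weakly homotopy equivalent to the space of continuous maps. We also prove that every open Riemann surface is conformally a complete minimal surface in each compact symmetric space of dimension at least three, and a complete surface of mean curvature one in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}
By the work of Uhlenbeck \cite{uhlenbeck} and Segal \cite{segal}, a harmonic map from a Riemann surface $M$ into a compact Lie group is locally encoded by a holomorphic curve in a loop group. When the uniton number is finite, this curve is defined on all of $M$ and lies in a finite dimensional variety. Burstall and Guest \cite{BG} sorted such curves by means of the Bruhat decomposition. Ferreira, Sim\~oes and Wood \cite{FSW} wrote them down for $\mathrm{U}(n)$ in terms of arbitrary meromorphic functions on $M$, and Correia and Pacheco \cite{CP}, whose paper is our starting point, related such functions to the Bruhat classes of $\SU(n)$. Thus maps of finite uniton number are as plentiful as meromorphic functions, whatever the topology and conformal type of $M$. They are, however, very special: in $\SU(2)$, each of them lies in a two-sphere.

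Arbitrary harmonic maps into a compact symmetric space are described by the holomorphic potentials of Dorfmeister, Pedit and Wu \cite{DPW}. These can be chosen freely only when $M$ is simply connected. Otherwise one has to solve the \emph{monodromy problem}, which asks that the monodromy be unitary for all values of the loop parameter and trivial for one of them \cite{DH}. This amounts to infinitely many nonlinear real equations for each generator of $\pi_1(M)$. They have been solved for particular families, such as cylinders and trinoids of constant mean curvature \cite{KMS,SKKR}, and near degenerate configurations by Traizet's implicit function method \cite{traizet}.

Here we show that on an open Riemann surface $M$ the monodromy problem can always be solved, and that harmonic maps are as flexible as holomorphic functions. Let $N=\G/\K$ be a compact symmetric space with $\K$ connected, for example a compact connected Lie group or a simply connected compact symmetric space. We prove that every harmonic map into $N$ defined near a Runge compact subset of $M$ can be approximated by harmonic maps $M\to N$, with prescribed jets on a closed discrete set (Theorem \ref{runge}). Moreover, the inclusion of the space of harmonic maps $M\to N$ in the space of continuous maps is a weak homotopy equivalence (Theorem \ref{whe}). Approximation and interpolation also hold for conformal minimal immersions when $\dim N\geq 3$, and for conformal immersions of mean curvature one in $\R^3$. These immersions can be chosen \emph{complete}, and injective if $\dim N\geq5$ (Theorem \ref{complete}). In particular, every open Riemann surface underlies a complete minimal surface in $\mathrm{S}^3$ and a complete surface of mean curvature one in $\R^3$. Finally, we prove the Calabi--Yau property: any such immersion of a compact bordered surface is a uniform limit of complete ones bounded by Jordan curves (Theorem \ref{CY}).

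Our model is the theory of minimal surfaces in $\R^n$, for which the corresponding results are due to Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, L\'arusson and L\'opez \cite{ADFL,AF,AL,FL}; see the monograph \cite{AFL}. There the period problem is finite dimensional. In curved spaces, the global results known to us concern classes of surfaces which come from holomorphic curves in a finite dimensional manifold. The closest are those on superminimal surfaces in $\mathrm{S}^4$ \cite{AFLar} and in self-dual Einstein four-manifolds \cite{forstneric}. From this theory we borrow the use of period dominating sprays and the general position argument \cite{AF}, the Riemann--Hilbert method \cite{ADFL}, and Nadirashvili's idea of pushing the boundary orthogonally to the position vector \cite{nadirashvili}. The new point is Lemma \ref{key}. It says that, thanks to the Iwasawa decomposition, varying the potential near a \emph{single} point of a closed curve controls all the monodromy equations of that curve at once. This holds at every harmonic map, with no nondegeneracy assumption.

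\section{Loop groups and the Iwasawa decomposition}
Let $\G$ be a compact connected matrix Lie group with an involution $\sigma$, let $\K$ be the identity component of the fixed group of $\sigma$, and write $\mathfrak g=\kk\oplus\p$ for the eigenspace decomposition. Give $N=\G/\K$ an invariant metric, with distance $d$ and base point $o$, and identify $T_oN=\p$. We extend the inner product $\langle\cdot,\cdot\rangle$ of $\p$ complex bilinearly to $\p^\C$. Every compact symmetric space is finitely covered by a space of this form.

We treat three classes of maps from a Riemann surface at the same time:
\begin{enumerate}
\item[(H)] harmonic maps into $N$;
\item[(M)] conformal minimal immersions into $N$, where $\dim N\geq 3$;
\item[(C)] conformal immersions into $\R^3$ with mean curvature one, that is, with $\Delta f=2f_x\times f_y$.
\end{enumerate}
A map of the class under consideration is called a \emph{solution}, and (M), (C) are the \emph{conformal cases}. In case (C) we set $N=\R^3$, $o=0$, $\G=\K=\SU(2)$ and $\kk=\p=\mathfrak{su}(2)$, identified with $\R^3$ so that $[x,y]=y\times x$.

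Let $\LG$ be the identity component of the group of loops $g:\mathrm{S}^1\to\G^\C$ of Sobolev class $H^1$ such that $g(-\lambda)=\sigma g(\lambda)$. In case (C) this last condition is omitted. Then $\LG$ is a complex Hilbert Lie group inside a Banach algebra of matrix loops. Let $\mathcal U$ be the subgroup of $\G$-valued loops, and $\LG^+$ the subgroup of loops $b$ which extend to holomorphic maps from the unit disc to $\G^\C$ with $b(0)\in\K^\C$. The paths $s\mapsto b(s\lambda)$ show that $\LG^+$ is connected. We denote the Lie algebras by $\Lg$, $\mathfrak U$, $\Lg^+$, so that $\Lg=\mathfrak U+\Lg^+$, and we put $\mathcal B=\{b\in\LG^+\,|\,b(0)\in\exp(i\kk)\}$.

\begin{thm}[\cite{DPW,PS}]\label{iwasawa}
Iwasawa decomposition: the multiplication $\mathcal U\times\mathcal B\to\LG$ is a diffeomorphism, and $\mathcal U\cap\LG^+=\K$.
\end{thm}

In cases (H) and (M), put $\hat\G=\G$ and define $\ev:\mathcal U\to\hat\G$ by $\ev(F)=F(1)$. In case (C), let $\hat\G=\SU(2)\ltimes\R^3$ act on $\R^3$ by rigid motions, write $\lambda=e^{i\theta}$, and let $\ev(F)$ be the value of $(F,\partial_\theta F\,F^{-1})$ at $\lambda=-i$; this is Sym's formula. In all cases $\ev$ is a homomorphism which maps $\K$ isomorphically onto the isotropy group of $o$, and
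\begin{equation}\label{dev}
d\ev(\lambda^{-1}X+Y+\lambda\bar X)\cdot o=X+\bar X\qquad (X\in\p^\C,\ Y\in\kk).
\end{equation}
In particular $\ev$ is a surjective submersion. Set
$$\Gamma=\ker\ev,\qquad \X=\Gamma\backslash\LG .$$
By Theorem \ref{iwasawa}, $\Gamma Fb\mapsto(\ev(F),b)$ identifies $\X$ with the real Hilbert manifold $\hat\G\times\mathcal B$. The group $\LG$ acts on $\X$ on the right. The submersion
$$\pi:\LG\to N,\qquad \pi(Fb)=\ev(F)\,o\quad (F\in\mathcal U,\ b\in\LG^+),$$
is invariant under $\LG^+$ on the right and descends to a map $\X\to N$, also denoted by $\pi$.

\section{Harmonic maps and holomorphic frames}

Throughout, $M$ is a connected open Riemann surface and $\omega$ is a nowhere vanishing holomorphic one-form on $M$. A compact set is \emph{Runge} if its complement has no relatively compact component. A \emph{domain} is a compact, possibly disconnected, subsurface with real analytic boundary. An \emph{admissible set} is the union of a domain and finitely many disjoint smooth arcs which meet it transversally at their end points and nowhere else. \emph{Graphs} are finite and embedded, with piecewise smooth edges; loops are allowed. A \emph{spine} of a connected domain $L$ is a graph in the interior $L^\circ$ which is a deformation retract of $L$. Every nonempty finite subset of $L^\circ$ is the vertex set of a spine, and a spine of a Runge domain is Runge.

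\subsection{Holomorphic frames}
Put $\A=\p^\C$ in case (H), and $\A=\{u\in\p^\C\setminus\{0\}\,|\,\langle u,u\rangle=0\}$ in the conformal cases. Set
$$V=\lambda^{-1}\p^\C\oplus\Lg^+,\qquad \V=\{\xi=\lambda^{-1}\xi_{-1}+\xi_+\in V\,|\,\xi_{-1}\in\A\}.$$
Both sets are invariant under $\Ad\,\LG^+$ and under multiplication by nonzero scalars. A complex Hilbert Lie group $\mathcal H$, with Lie algebra $\mathfrak H$, acts affinely on $V$ and transitively on $\V$. In case (H) it is the group of translations. In the conformal cases it is $\mathrm{SO}(\p^\C)\times\Lg^+$, which rotates $\xi_{-1}$ and translates $\xi_+$.

Given a continuous $V$-valued map $\xi$ along a piecewise smooth path $\gamma:[0,1]\to M$, let $T_\gamma(\xi)\in\LG$ be the value at $1$ of the solution of $T^{-1}T'=\xi(\gamma)\,\omega(\gamma')$, $T(0)=1$. It depends smoothly on $\xi$ in the uniform norm. If $\xi$ is holomorphic, it depends only on the homotopy class of $\gamma$.

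\begin{defn}
Let $S\subset M$ be an open set, an admissible set or a graph. A \emph{frame} on $S$ is a pair of continuous maps $\psi:S\to\X$ and $\xi:S\to\V$, with $\xi$ holomorphic on $S^\circ$, such that $\psi(\gamma(1))=\psi(\gamma(0))\,T_\gamma(\xi)$ for every piecewise smooth path $\gamma$ in $S$. We call $\xi$ the \emph{potential}.
\end{defn}

Locally we write $\psi=\Gamma Fb$ as in Theorem \ref{iwasawa}. The maps $b$ and $\phi=\ev(F)$ are globally defined. The following is essentially contained in \cite{DH,DPW}.

\begin{prop}\label{frames}
Let $U\subseteq M$ be open. The solutions on $U$ are exactly the maps $f=\pi\circ\psi$, where $(\psi,\xi)$ is a frame on $U$. In the conformal cases the length element of $f$ is
\begin{equation}\label{metric}
\sqrt2\,\big|\Ad_{b(0)}\xi_{-1}\big|\,|\omega| .
\end{equation}
\end{prop}
\begin{proof}
Let $f:U\to N$ be smooth. Since $\K$ is connected and $U$ has the homotopy type of a one-dimensional complex, $f$ has a lift $\phi:U\to\hat\G$. By \eqref{dev} there is a unique form
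\begin{equation}\label{alpha}
\alpha=\lambda^{-1}\alpha'+\alpha_0+\lambda\overline{\alpha'},
\end{equation}
with $\alpha'$ a $\p^\C$-valued $(1,0)$-form and $\alpha_0$ a $\kk$-valued form, such that $d\ev(\alpha)=\phi^{-1}d\phi$. A change of lift changes $\alpha$ by a $\K$-valued gauge transformation. In cases (H) and (M), $\alpha$ is flat if and only if $f$ is harmonic \cite{DPW,uhlenbeck}. In case (C) the lift $(1,f)$ gives $\alpha=(\lambda^{-1}-i)\partial f+(\lambda+i)\bar\partial f$, whose curvature
$$(\lambda-\lambda^{-1}+2i)\big(f_{z\bar z}-i[f_z,f_{\bar z}]\big)\,dz\wedge d\bar z$$
vanishes if and only if $\Delta f=2f_x\times f_y$. Moreover $\phi^{-1}df=\alpha'+\overline{\alpha'}$. Hence $f$ is a solution if and only if $\alpha$ is flat and $\alpha'/\omega$ takes values in $\A$.

Given a frame, we have locally $\psi=\Gamma Fb$ with $(Fb)^{-1}d(Fb)=\xi\omega$. Then $F^{-1}dF=\Ad_b(\xi)\omega-db\,b^{-1}$ takes values in $\mathfrak U\cap V$. So it has the form \eqref{alpha}, with $\alpha'=\Ad_{b(0)}(\xi_{-1})\omega$. Thus $\pi\circ\psi$ is a solution, and \eqref{metric} follows.

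Conversely, let $f$ be a solution. Locally $\alpha=F^{-1}dF$ with $\ev(F)=\phi$, and the coset $\Gamma F$ is globally defined. The $(0,1)$-part $\beta$ of $\alpha$ takes values in $\Lg^+$. The equation
\begin{equation}\label{dbar}
\bar\partial h+\beta h=0
\end{equation}
has local $\LG^+$-valued solutions \cite{DPW}, which define a topologically trivial holomorphic principal $\LG^+$-bundle over $U$. By Bungart's extension of Grauert's theorem \cite{bungart}, a topologically trivial holomorphic principal bundle over a Stein manifold, with a complex Banach Lie group as structure group, is holomorphically trivial. So \eqref{dbar} has a solution $h:U\to\LG^+$. Then $Fh$ is holomorphic, and $\psi=\Gamma Fh$, $\xi\omega=\Ad_{h^{-1}}\alpha+h^{-1}dh$ define a frame for $f$.
\end{proof}

We shall use three immediate consequences of the definition. First, let $\xi$ be a holomorphic map into $\V$ defined near a connected domain $L$, and let $E$ be a spine of $L$. If points $x_v\in\X$ are given at the vertices of $E$, and
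\begin{equation}\label{closing}
x_v\,T_e(\xi)=x_w\quad\mbox{for each edge $e$ from $v$ to $w$},
\end{equation}
then there is a unique frame $(\psi,\xi)$ near $L$ with $\psi(v)=x_v$. These are the monodromy equations. Second, if a sequence of frames on a connected admissible set has a fixed value at one point and the potentials converge uniformly, then the maps $\pi\circ\psi$ converge uniformly, and smoothly on compact subsets of the interior. Third, if two frames agree at an interior point and their potentials agree there to order $k$, then the two solutions have the same $k$-jet at that point.

\subsection{Approximation of potentials}
We recall the forms of the theorems of Runge, Mergelyan and Oka--Grauert that we need.

\begin{thm}[{\cite[Sections 1.12 and 1.13]{AFL}}]\label{mergelyan}
Let $S\subset M$ be Runge.
\begin{enumerate}
\item[a)] If $S$ is a graph, every continuous function on $S$ is a uniform limit of holomorphic functions on $M$.
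\item[b)] If $S$ is a connected domain and $p_0\in S^\circ$, every continuous function on $\partial S$ is a uniform limit of meromorphic functions on $M$ with no pole other than $p_0$.
\item[c)] If $S$ is admissible and $Y$ is a connected homogeneous space of a complex Lie group, every continuous map $S\to Y$ which is holomorphic on $S^\circ$ is a uniform limit of holomorphic maps $M\to Y$ agreeing with it to a given order on a given finite subset of $S^\circ$.
\end{enumerate}
\end{thm}

These statements also hold for maps into $\Lg^+$. Indeed, the Fourier truncations of $\Lg^+$ have finite rank and converge to the identity uniformly on compact sets, and the small errors in finitely many jets can be removed by adding small multiples of fixed holomorphic functions. Consequently c) holds for maps into $\V\cong\A\times\Lg^+$.

\section{The Oka principle for harmonic maps}

\subsection{Correction of the monodromy}
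Approximating a potential destroys the equations \eqref{closing}. The next two results restore them.

\begin{lem}\label{key}
For all $\Psi\in\LG$ and $\xi\in\V$ we have $\Lie\Gamma+\Ad_\Psi(T_\xi\V)=\Lg$.
\end{lem}
\begin{proof}
Write $\Psi=Fb$. Since $\Gamma$ is normal in $\mathcal U$, $\Ad_F$ preserves $\Lie\Gamma$. Since also $\Ad_b$ preserves $\V$, we may assume that $\Psi=1$. Put $u=\xi_{-1}$, so that $T_\xi\V=\lambda^{-1}T_u\A\oplus\Lg^+$. As $\Lg=\mathfrak U+\Lg^+$, it suffices to prove that $d\ev$ maps $\mathfrak U\cap T_\xi\V$ onto the Lie algebra of $\hat\G$.

This intersection contains $\lambda^{-1}X+Y+\lambda\bar X$ for all $X\in T_u\A$ and $Y\in\kk$. By \eqref{dev}, it remains to see that the real parts of the vectors of $T_u\A$ fill $\p$. In case (H) this is clear. In the conformal cases $T_u\A$ is the complex hyperplane $u^\perp$. A real vector orthogonal to all its real parts is orthogonal to $u^\perp$, hence is a multiple of $u$. Being real and isotropic, it vanishes.
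\end{proof}

\begin{prop}\label{correction}
Let $(\psi,\xi)$ be a frame on a Runge graph $E$ and let $k\in\mathbb N$. There are holomorphic functions $h_e$ on $M$, one for each edge, vanishing to order $k$ at all vertices, with the following property. Let $\xi':E\to V$ be continuous and uniformly close to $\xi$, and for each vertex $v$ let $x_v\in\X$ be close to $\psi(v)$. Then there are $t_e\in\mathfrak H$, depending smoothly on $\xi'$ and the $x_v$, such that the corrected potential
$$\exp\Big(\sum_e h_et_e\Big)\cdot\xi'$$
satisfies \eqref{closing}. If $\xi'$ already satisfies \eqref{closing}, then all $t_e$ vanish.
\end{prop}
\begin{proof}
Let $Z$ be the real Hilbert space $\Lg/\Lie\Gamma$, and write $[Y]$ for the class of $Y\in\Lg$. Along an edge $e$ from $v$ to $w$, write $\psi=\Gamma\Psi_e$ with $\Psi_e^{-1}d\Psi_e=\xi\omega$. Identify $Z$ with $T_{\psi(w)}\X$ by sending $[Y]$ to the initial velocity of $s\mapsto\Gamma\exp(sY)\Psi_e(w)$. By variation of constants, the derivative at $\xi$ of the map $\xi'\mapsto\psi(v)T_e(\xi')$ is
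\begin{equation}\label{variation}
\dot\xi\longmapsto\Big[\int_e\Ad_{\Psi_e}(\dot\xi)\,\omega\Big].
\end{equation}
Choose a smooth interior point $q_e$ of $e$. The infinitesimal action maps $\mathfrak H$ onto $T_{\xi(q_e)}\V$. So, by Lemma \ref{key}, the bounded real linear map
$$\mathfrak H\to Z,\qquad t\mapsto\big[\Ad_{\Psi_e(q_e)}(t\cdot\xi(q_e))\big],$$
is onto. Let $R_e$ be its right inverse with image orthogonal to its kernel.

For the moment, let $h_e$ be a continuous function on $E$, supported in a short subarc around $q_e$, such that $h_e\omega$ is a probability measure on $e$. Consider the map
\begin{equation}\label{period}
(z_e)_e\longmapsto\Big(\psi(v)\,T_e\big(\exp\big({\textstyle\sum_{e'}}h_{e'}R_{e'}z_{e'}\big)\cdot\xi\big)\Big)_e,\qquad z_e\in Z.
\end{equation}
The operators $t\mapsto\Ad_{\Psi_e(q)}(t\cdot\xi(q))$ are norm continuous in $q$. Hence, by \eqref{variation}, the derivative of \eqref{period} at $0$ is within $1/4$ of the identity in operator norm when the subarcs are short enough.

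Take a holomorphic function $h_0$ on $M$ which vanishes to order $k$ at the vertices and has no other zero. Approximating $h_e/h_0$ by Theorem \ref{mergelyan} a), we may replace each $h_e$ by a holomorphic multiple of $h_0$ so close to it on $E$ that the derivative remains invertible. The implicit function theorem, with parameters $\xi'$ and $x_v$, now gives $t_e=R_ez_e$. The last assertion follows from its uniqueness statement.
\end{proof}

Observe that closeness is required only on $E$. If $\xi'$ is a holomorphic map into $\V$ on a larger set, then so is the corrected potential, however large $\xi'$ may be away from $E$.

\subsection{Approximation and interpolation}

\begin{lem}\label{step}
Let $S\subset L^\circ$ be nonempty Runge domains, with $L$ connected, let $D\subset S$ be finite and let $k\in\mathbb N$. Let $f:M\to N$ be continuous and a solution near $S$. Then $f$ is the limit, in the $C^\infty$ topology on $S$, of solutions defined near $L$ which are homotopic to $f$ on $L$ and have the same $k$-jets as $f$ on $D$.
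\end{lem}
\begin{proof}
Enlarge $S$ slightly, so that $D\subset S^\circ$ and only smooth convergence on compact subsets of $S^\circ$ is needed. Choose a frame $(\psi,\xi)$ for $f$ near $S$. Each component of $L\setminus S^\circ$ meets both $\partial S$ and $\partial L$. Hence we can attach arcs to $S$ so as to obtain an admissible set $S'\subset L^\circ$ which is a deformation retract of $L$, and therefore Runge.

We first extend the frame over each of these arcs $\gamma:[0,1]\to M$. Near $0$ and $1$, the maps $\phi$, $b$ and $X=\Ad_{b(0)}(\xi_{-1})\,\omega(\gamma')$ are already defined. Choose a smooth path $c$ in $N$ which equals $f\circ\gamma$ near the ends and is homotopic to it with fixed ends. In the conformal cases choose $c$ regular. Since $\K$ and $\LG^+$ are connected, $\phi$ extends to a smooth lift of $c$ and $b$ extends to a smooth path in $\LG^+$. Also $X$ extends to a smooth path in $\A$ with $X+\bar X=\phi^{-1}c'$. Indeed, at each time the solutions of this equation form an affine space in case (H), and a sphere of dimension $\dim N-2\geq1$ in the conformal cases.

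By \eqref{dev} there is a path $Y$ in $\kk$ with $d\ev(\lambda^{-1}X+Y+\lambda\bar X)=\phi^{-1}\phi'$. Solve
$$F^{-1}F'=\lambda^{-1}X+Y+\lambda\bar X$$
in $\mathcal U$, with an initial value which $\ev$ maps to that of $\phi$. Then $\ev(F)=\phi$ all along the arc, so $\Gamma Fb$ agrees with $\psi$ near both ends. As $(Fb)^{-1}(Fb)'$ takes values in $\V$, we have obtained a frame on $S'$.

By Theorem \ref{mergelyan} c), its potential is a uniform limit on $S'$ of holomorphic maps $\xi_m:M\to\V$ with the same $k$-jets on $D$. Choose a spine $E\subset S'$ of $L$ having the points of $D$ among its vertices. Correct $\xi_m$ by Proposition \ref{correction}, with $x_v=\psi(v)$. The corrections tend to zero and preserve the jets. The corrected potentials define frames near $L$, whose solutions converge to $\pi\circ\psi$ on $S'$. For large $m$ these solutions are homotopic to $f$ on $S'$, hence on $L$.
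\end{proof}

\begin{thm}\label{runge}
Consider any of the classes {\rm (H)}, {\rm (M)}, {\rm (C)}. Let $C$ be a Runge compact subset of the open Riemann surface $M$, let $D\subset M$ be closed and discrete, and let $k:D\to\mathbb N$. Let $f:M\to N$ be a continuous map which is a solution near $C\cup D$. Then $f$ is homotopic to a solution $\tilde f:M\to N$ which has the same $k(p)$-jet as $f$ at each $p\in D$, and which is as close to $f$ on $C$ as we wish, together with any finite number of derivatives.
\end{thm}
\begin{proof}
If $C$ is empty, deform $f$ into a solution on a small disc away from $D$ and take $C$ to be its centre. Choose an exhaustion of $M$ by Runge domains $L_j\subset L_{j+1}^\circ$, $j\geq0$, whose boundaries miss $D$, such that $C\subset L_0^\circ$, $f$ is a solution near $L_0$, and $L_j$ is connected for $j\geq1$.

Starting from $f_0=f$, we construct continuous maps $f_j:M\to N$ which are homotopic to $f$, are solutions near $L_j\cup D$, and have the required jets. Apply Lemma \ref{step} to $f_{j-1}$, with $L=L_j$ and with $S$ the union of $L_{j-1}$ and small discs around the points of $D\cap L_j\setminus L_{j-1}$. Use the homotopy to join the resulting solution to $f_{j-1}$ across a thin collar outside $L_j$. This gives $f_j$, as close as we wish to $f_{j-1}$ in any $C^l$ norm on $L_{j-1}$.

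If the approximations are close enough, the $f_j$ converge smoothly on compact sets to a map $\tilde f$ which approximates $f$ on $C$ and, in the conformal cases, is an immersion on each $L_j$. So $\tilde f$ is a solution with the required jets. It is homotopic to $f$ along every closed curve. Since $M$ has the homotopy type of a one-dimensional complex and $\pi_1(N)$, a quotient of $\pi_1(\hat\G)$, is abelian, $\tilde f$ is homotopic to $f$.
\end{proof}

Since $N$ is connected, a solution given only near $C\cup D$ always extends continuously to $M$ after its neighbourhood is shrunk. So the theorem applies to every such solution.

\begin{rem}
The Runge condition is needed. For a harmonic map $f$ into a Lie group the form $*f^{-1}df$ is closed, so the harmonic map $\exp(Y\log|z|)$, $Y\neq0$, on an annulus is not a limit of harmonic maps defined on $\C$. Approximation fails on closed surfaces, where the Hopf differentials lie in a finite dimensional space. It also fails for conformal minimal immersions into hyperbolic space: these have curvature at most $-1$, so there are none defined on $\C$.
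\end{rem}

\subsection{The homotopy type of the space of harmonic maps}
Let $\mathrm{Harm}(M,N)\subset\mathrm{Map}(M,N)$ be the spaces of harmonic and of continuous maps, with the compact-open topology. On the first space this is also the $C^\infty$ topology, by elliptic regularity. We need a version of \eqref{dbar} with parameters.

\begin{lem}\label{param}
Let $\beta_p$ be a continuous family of smooth $\Lg^+$-valued $(0,1)$-forms on $M$, with $p$ in a compact metric space $Q$. There is a family of smooth maps $h_{p,s}:M\to\LG^+$, continuous in $(p,s)\in Q\times[0,1]$ for the local $C^1$ topology, with $h_{p,0}=1$ and $\bar\partial h_{p,s}+s\beta_ph_{p,s}=0$.
\end{lem}
\begin{proof}
Exhaust $M$ by Runge domains $L_j\subset L_{j+1}^\circ$. On $L_j$, consider the map $h\mapsto-\bar\partial h\,h^{-1}$ from the H\"older class $C^{1,1/2}$ to the class $C^{0,1/2}$. Its derivative $hv\mapsto-\Ad_h\bar\partial v$ has a bounded right inverse, given by a Cauchy transform. Its image contains each $s\beta_p$, as we saw in Proposition \ref{frames}. Two points of a fibre differ by a holomorphic factor on the right. Hence the solutions on $L_j$ form a principal bundle over $Q\times[0,1]$, and the section $1$ over $Q\times\{0\}$ extends to a global section $h^j$.

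The maps $a_{p,s}=(h^{j+1}_{p,s})^{-1}h^j_{p,s}$ are holomorphic on $L_j^\circ$, and $a_{p,0}=1$. For large $n$ they are the products of the factors $a_{p,(l-1)s/n}^{-1}\,a_{p,ls/n}$, $1\leq l\leq n$, which are uniformly close to $1$. By Runge's theorem and a partition of unity in the parameters, we can approximate the logarithms of these factors on $L_{j-1}$ by continuous families of holomorphic maps $M\to\Lg^+$ which vanish for $s=0$. Multiplying $h^{j+1}$ on the right by their exponentials, we make it as close as we wish to $h^j$ on $L_{j-1}$. Doing this successively, we obtain a sequence which converges to the required family.
\end{proof}

\begin{thm}\label{whe}
For every open Riemann surface $M$, the inclusion $\mathrm{Harm}(M,\G/\K)\to\mathrm{Map}(M,\G/\K)$ is a weak homotopy equivalence.
\end{thm}
\begin{proof}
We are in case (H), so $\V=V$ is a vector space. Let $P$ be a closed ball and $f_p$, $p\in P$, a continuous family of maps which are harmonic for $p\in\partial P$. We must deform it, relative to $\partial P$, into a family of harmonic maps.

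Since $P\times M$ has the homotopy type of a one-dimensional complex, there is a continuous family of lifts $\phi_p:M\to\G$. Over $\partial P$ we may take it to be a continuous family of smooth maps. Apply Lemma \ref{param} to the corresponding forms $\beta_p$, $p\in\partial P$. As in Proposition \ref{frames}, we get a continuous family of frames $(\psi_p,\xi_p)$ on $M$, with $\psi_p=(\phi_p,1)\,h_{p,1}$. The homotopy $h_{p,s}$ shows that $\psi$ extends to a continuous lift $P\times M\to\X$ of $f$.

Exhaust $M$ by connected Runge domains $L_j\subset L_{j+1}^\circ$, where $L_0$ is a disc with centre $q_0$. We deform $\psi$ inductively, relative to $\partial P$, into a family of frames near $L_j$. For $j=0$, extend the family $\xi_p$ continuously over $P$ and integrate near $L_0$ with initial value $\psi_p(q_0)$. Since $L_0$ retracts to $q_0$, the result is homotopic to $\psi$ there, and we cut off the homotopy outside a neighbourhood of $L_0$.

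Suppose that we have a family of frames near $L_j$. Attach arcs to $L_j$ to get an admissible deformation retract $S$ of $L_{j+1}$. After a small homotopy, fixed over $\partial P$ and near $L_j$, the restrictions of the $\psi_p$ to the arcs form a continuous family of $C^1$ paths. By Lemma \ref{key}, the infinitesimal action maps $V$ onto every tangent space of $\X$. So the values of a potential which produce a given velocity form a nonempty closed affine subspace of $V$, varying continuously. Extend $\xi$ continuously from the set where it is already defined, and project orthogonally onto these subspaces. This gives a continuous family of frames on $S$.

By Theorem \ref{mergelyan} c) and a partition of unity on $P$, we approximate $\xi$ uniformly on $P\times S$ by a continuous family of holomorphic maps $\xi'_p:M\to V$. Near $\partial P$ we use the given potentials, composed with the radial retraction, so that $\xi'_p=\xi_p$ for $p\in\partial P$. Now apply Proposition \ref{correction} on a spine $E\subset S$ with $q_0$ as a vertex, taking $x_v=\psi_p(v)$. In its proof the lifts $\Psi_e$ can be chosen continuous in $p$, because $P$ is contractible. The right inverses $R_e$ are then continuous in $p$, and by compactness one choice of the functions $h_e$ serves for all $p$. So the corrections are continuous in $p$, uniformly small, and zero on $\partial P$.

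We obtain a family of frames near $L_{j+1}$ which is unchanged over $\partial P$ and is joined to $\psi$ on $P\times S$ by an arbitrarily small homotopy. Since $S$ is a deformation retract of a neighbourhood of $L_{j+1}$, this extends to a homotopy between the two families on that neighbourhood, relative to $\partial P$. We cut it off further out. This completes the induction step.

If the approximations are close enough, the potentials converge locally uniformly on $P\times M$, while $\psi_p(q_0)$ never changes. So the frames converge to a continuous family of frames on $M$. The projections to $N$ of the homotopies are summably small on each compact set, and their concatenation is the required deformation.
\end{proof}

\section{Complete conformal immersions}
In this section we consider the conformal cases. We fix a connected domain $L$, a finite set $D\subset L^\circ$, a point $p_0\in L^\circ$ and an integer $k\geq1$. When working near $L$ we may shrink $M$, and so we assume that $L$ is Runge. For a solution $f$ near $L$, let $\rho(f)$ be the distance from $p_0$ to $\partial L$ in the induced metric.

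\subsection{A Riemann--Hilbert deformation}
By a theorem of Ahlfors \cite{ahlfors} and reflection, there is a nonconstant holomorphic function $g$ near $L$ with $|g|=1$ on $\partial L$. Composing with a finite Blaschke product, we may assume that $g$ vanishes on $D\cup\{p_0\}$. Since $dg\neq0$ on $\partial L$, a collar of $\partial L$ in $L$ is fibred by the \emph{radial arcs} on which $\arg g$ is constant.

\begin{prop}\label{RH}
Let $(\psi,\xi)$ be a frame near $L$, with solution $f$, let $\eta:\partial L\to\V$ be continuous and let $\epsilon>0$. There are continuous maps $\tilde\eta:\partial L\to V$ and $\nu:\partial L\to\mathrm{S}^1$ with $|\tilde\eta-\nu\eta|<\epsilon$, numbers $r_m\to1$ with $r_m^m\to0$, and frames $(\psi_m,\xi_m)$ near $L$, with solutions $f_m$, such that:
\begin{enumerate}
\item[a)] $f_m$ and $f$ have the same $k$-jets on $D$, and their $C^k$ distance on $\{|g|\leq r_m\}$ tends to $0$;
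\item[b)] if $r_m\leq|g(q)|\leq1$ and $p\in\partial L$ is the end of the radial arc through $q$, then, uniformly in $q$,
\begin{align}
\xi_m\omega&=\big(\tilde\eta(p)+o(1)\big)\,d(g^{2m})+O\big(1+\sqrt m\,|g|^m\big)\,dg\quad\mbox{at $q$},\label{RH1}\\
\psi_m(q)&=\psi(p)\,\big(\exp\big(g(q)^{2m}\tilde\eta(p)\big)+o(1)\big).\label{RH2}
\end{align}
\end{enumerate}
\end{prop}
\begin{proof}
Let $n=\dim N$. Choose coordinates $(s,t,x)\in\C\times\C\times\C^{n-2}$ on $\p^\C$ in which the quadratic form is $2st+x\cdot x$. Put $a=a(x)=(1,-\frac12x\cdot x,x)$ and $a'=\partial a/\partial x_1$, so that $\langle a,a\rangle=\langle a,a'\rangle=0$ and $\langle a',a'\rangle=1$. The endomorphism $E_xu=\langle a,u\rangle a'-\langle a',u\rangle a$ is skew-symmetric and polynomial in $x$, and
\begin{equation}\label{unipotent}
\exp(\tau E_x)u=u+\tau E_xu-\tfrac12\tau^2\langle a,u\rangle\,a .
\end{equation}

Put $u=\xi_{-1}$ and $\kappa=dg/(g\omega)$. Hyperplane sections of $\A$ have real codimension two. So, after a small perturbation of $\eta$, we may assume that neither the first coordinate of $\eta_{-1}$ nor $\langle\eta_{-1},u\rangle$ vanishes on $\partial L$. Then $\eta_{-1}$ is a nonzero multiple of $a(x)$ for a continuous map $x:\partial L\to\C^{n-2}$, and there are unique continuous functions $y>0$ and $\nu\in\mathrm{S}^1$ on $\partial L$ with
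$$-\frac{y^2\langle a(x),u\rangle}{4\kappa}\,a(x)=\nu\eta_{-1}.$$
Set $\mu=2\kappa\nu\eta_+$. By Theorem \ref{mergelyan} b), replace $x$, $y$ and $\mu$ by meromorphic maps, with no pole other than $p_0$, which are so close to them on $\partial L$ that
$$\tilde\eta=-\lambda^{-1}\frac{y^2\langle a(x),u\rangle}{4\kappa}\,a(x)+\frac{\mu}{2\kappa}$$
is as close as required to $\nu\eta$. Define
$$\xi'_m=\lambda^{-1}\exp\big(\sqrt m\,y\,g^mE_x\big)u+\xi_++m\,g^{2m}\mu .$$
For large $m$ this is a holomorphic map into $\V$ near $L$, with the same $k$-jets as $\xi$ on $D$. It converges to $\xi$ on compact subsets of $L^\circ$. Since $d(g^{2m})=2m\kappa g^{2m}\omega$, formula \eqref{unipotent} gives, near $\partial L$,
\begin{equation}\label{expand}
\xi'_m\omega=\tilde\eta\,d(g^{2m})+\big(\xi+\sqrt m\,y\,g^m\lambda^{-1}E_xu\big)\omega .
\end{equation}

Take a spine of $L$ with vertex set $D\cup\{p_0\}$, and correct $\xi'_m$ by Proposition \ref{correction}, with $x_v=\psi(v)$. We obtain frames $(\psi_m,\xi_m)$ near $L$, where $\xi_m$ is the image of $\xi'_m$ under affine maps tending to the identity uniformly on $L$. On each compact subset of $L^\circ$ we have $\psi_m=\psi\,(1+o(1))$, and $f_m\to f$ smoothly. Let $r_m\to1$ so slowly that $r_m^m\to0$, that a) holds, and that $\psi_m=\psi\,(1+o(1))$ uniformly on $\{|g|\leq r_m\}$. Then \eqref{RH1} follows from \eqref{expand}.

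On the part of a radial arc where $|g|\geq r_m$, the form $d(g^{2m})$ has $L^1$ norm at most $1$, and the $L^1$ norm of $(1+\sqrt m|g|^m)\,dg$ tends to $0$. So $\xi_m\omega-\tilde\eta(p)\,d(g^{2m})$ tends to $0$ in $L^1$ there. By Gronwall's inequality and $r_m^{2m}\to0$, the transport of $\xi_m$ from the inner end of this arc to $q$ is $\exp(g(q)^{2m}\tilde\eta(p))+o(1)$. At the inner end, $\psi_m=\psi(p)(1+o(1))$. This proves \eqref{RH2}.
\end{proof}

\begin{lem}\label{radius}
Let $f_0$ be a solution near $L$, let $C\subset L^\circ$ be compact and let $\epsilon,R>0$. There is a solution $f$ near $L$ with $\rho(f)>R$, which has the same $k$-jets as $f_0$ on $D$ and is $\epsilon$-close to $f_0$, both uniformly on $L$ and in the $C^k$ norm on $C$.
\end{lem}
\begin{proof}
By Taylor's formula there are $c_0$ and $\epsilon_0>0$, the latter less than the injectivity radius, such that
\begin{equation}\label{cosine}
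d(\exp_ov,\exp_ow)^2\leq|w|^2-2\langle v,w\rangle+c_0|v|^2\quad\mbox{for }|v|,|w|\leq\epsilon_0 .
\end{equation}
We may assume that $\epsilon<\epsilon_0$. We claim that there are $c,\delta_0>0$, depending only on $N$, with the following property. If $0<\delta<\delta_0$ and $f$ is a solution near $L$ with $d(f,f_0)<\epsilon_0$ on $L$, then there is a solution $f'$ near $L$, with the same $k$-jets on $D$ and arbitrarily $C^k$-close to $f$ on $C$, such that
\begin{equation}\label{claim}
\rho(f')>\rho(f)+\delta,\qquad \max_Ld(f',f_0)^2\leq\max_Ld(f,f_0)^2+c\delta^2 .
\end{equation}
The lemma follows by applying the claim $\lceil R/\delta\rceil$ times, with $\delta$ so small that $c(R+\delta)\delta<\epsilon^2$.

To prove the claim, take a frame $\psi=\Gamma Fb$ for $f$. On $\partial L$ write $f_0=\phi\exp_ow$, where $w:\partial L\to\p$ is continuous and $|w|=d(f,f_0)$. Approximate $w$ by a nowhere vanishing map. Its orthogonal complement is an orientable, hence trivial, bundle of rank at least two over $\partial L$. So there is a continuous map $X:\partial L\to\A$ with $|X|=1$ and $|\langle X,w\rangle|\leq\delta$. Apply Proposition \ref{RH} to $\eta=\delta\,\Ad_{b^{-1}}(\lambda^{-1}X)$, with a tolerance so small that
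$$|\Ad_b\tilde\eta-\delta\nu\lambda^{-1}X|\leq\delta^2 .$$
We show that $f'=f_m$ satisfies \eqref{claim} for large $m$. The constants in the terms $O(\delta)$ and $O(\delta^2)$ below depend only on $N$.

Let $q$ and $p$ be as in b). For large $m$, \eqref{RH2} gives
$$\psi_m(q)=\Gamma F(p)\,G_m\,b(p),\qquad G_m=\exp\big(\zeta\lambda^{-1}X(p)\big)+O(\delta^2),$$
for some $\zeta$ with $|\zeta|\leq\delta$. By \eqref{dev}, the derivative of $\pi$ at $1$ sends $\lambda^{-1}X$ to $X+\bar X$. Hence $f_m(q)=\phi(p)\exp_ov$, with $v=2\,\mathrm{Re}(\zeta X(p))+O(\delta^2)$. Both $\langle v,w(p)\rangle$ and $|v|^2$ are $O(\delta^2)$, so \eqref{cosine} yields
$$d(f_m(q),f_0(p))^2\leq d(f(p),f_0(p))^2+O(\delta^2).$$
Since $d(f_0(q),f_0(p))\to0$, this and a) give the second inequality in \eqref{claim}.

The $\mathcal B$-factor of $G_m$ is $1+O(\delta)$, and \eqref{metric} is unchanged when $b$ is multiplied on the left by an element of $\K$. So, if $\delta_0$ is small and $m$ is large, \eqref{RH1} shows that the length element of $f_m$ on $\{|g|\geq r_m\}$ is at least
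$$\tfrac54\delta\,|d(g^{2m})|-c_1\big(1+\sqrt m\,|g|^m\big)|dg|,$$
where $c_1$ is independent of $m$. Every path which crosses this collar therefore has length at least
$$\int_{r_m}^1\Big(\tfrac54\delta\cdot2m\,s^{2m-1}-c_1\big(1+\sqrt m\,s^m\big)\Big)ds=\tfrac54\delta+o(1).$$
By a), the distance from $p_0$ to $\{|g|=r_m\}$ in the metric of $f_m$ tends to $\rho(f)$. This gives the first inequality in \eqref{claim}.
\end{proof}

\subsection{General position}

\begin{lem}\label{generic}
Let $f$ be a solution near $L$. Put $B=L$ if $\dim N\geq5$ and $f$ is injective on $D$, and $B=\partial L$ otherwise. Then $f$ is a $C^\infty$ limit on $L$ of solutions which are injective on $B$ and have the same $k$-jets as $f$ on $D$.
\end{lem}
\begin{proof}
We may assume that $D$ is nonempty. Take a frame $(\psi,\xi)$ for $f$ near a slightly larger domain $L'$. Since $f$ is an immersion, there is an open neighbourhood $O$ of the diagonal in $L\times L$ which contains no double point of any map $C^1$-close to $f$. The set $\Sigma$ of pairs $(p,q)\in B^2\setminus O$ with $f(p)=f(q)$ is compact.

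Let $(p,q)\in\Sigma$. One of the two points, say $q$, is not in $D$. Apply Proposition \ref{correction} to a spine of $L'$ with vertex set $D\cup\{p,q\}$, with $\xi'=\xi$ and $x_v=\psi(v)$ for $v\neq q$. Let $x_q$ depend on a small parameter $s\in\R^{\dim N}$, with $x_q(0)=\psi(q)$, so that $s\mapsto\pi(x_q(s))$ is a local diffeomorphism. We get frames with potentials $\exp(t(s))\cdot\xi$, where $t(0)=0$. For their solutions $f_s$, the difference $f_s(q')-f_s(p')$, taken in a chart of $N$, has surjective derivative at $s=0$ when $(p',q')=(p,q)$, and hence when $(p',q')$ is near $(p,q)$.

Cover $\Sigma$ by finitely many such neighbourhoods, with corresponding maps $t_1(s_1),\ldots,t_l(s_l)$. Correct the potential $\exp(\sum t_i(s_i))\cdot\xi$ by Proposition \ref{correction}, now on a spine with vertex set $D$ and with $x_v=\psi(v)$. When only one $s_i$ is nonzero, the correction vanishes. So the resulting smooth family of solutions $f_s$, $s=(s_1,\ldots,s_l)$, contains each of the previous families, and it preserves the $k$-jets on $D$. For small $s$, the map $(s,p,q)\mapsto(f_s(p),f_s(q))$, with $(p,q)\in B^2\setminus O$, is then transverse to the diagonal of $N\times N$. Since $2\dim B<\dim N$, Sard's theorem shows that $f_s$ is injective on $B$ for almost every small $s$.
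\end{proof}

\subsection{Complete immersions with prescribed conformal structure}

\begin{thm}\label{complete}
In cases {\rm (M)} and {\rm (C)}, the immersion $\tilde f:M\to N$ of Theorem \ref{runge} can be chosen complete. If $\dim N\geq5$ and $f$ is injective on $D$, it can also be chosen injective. In particular, every open Riemann surface admits a complete conformal minimal immersion into every compact symmetric space of dimension at least three, and a complete conformal immersion of mean curvature one into $\R^3$.
\end{thm}
\begin{proof}
Fix $p_0\in L_0^\circ$ in the proof of Theorem \ref{runge}. At the $j$-th step, after Lemma \ref{step}, apply Lemmas \ref{radius} and \ref{generic} on $L_j$. These changes are uniformly small on $L_j$, smoothly small on $L_{j-1}$, and preserve the jets. So we may assume that the distance from $p_0$ to $\partial L_j$ in the metric of $f_j$ exceeds $j$ and, under the additional hypothesis, that $f_j$ is an embedding of $L_j$. Both conditions are open in the $C^1$ topology on $L_j$. Hence they hold for $\tilde f$ if the later approximations are close enough. For the last assertion take $C=D=\emptyset$, and compose with a finite covering if necessary.
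\end{proof}

Every compact bordered Riemann surface is a domain in its double with one point removed. So the next theorem applies to all such surfaces.

\begin{thm}\label{CY}
In cases {\rm (M)} and {\rm (C)}, every solution defined near a connected domain $L$ is a uniform limit on $L$ of continuous maps $\tilde f:L\to N$ which are complete solutions on $L^\circ$ and are injective on $\partial L$. If $\dim N\geq5$, they can be chosen injective on $L$.
\end{thm}
\begin{proof}
Let $B$ be as in Lemma \ref{generic}, with $D=\emptyset$, and fix a metric on $L$. Let $f_0$ be the given solution. Lemmas \ref{radius} and \ref{generic} give inductively solutions $f_j$ near $L$, and domains $C_j$ exhausting $L^\circ$, with these properties: $f_j$ is injective on $B$; the distance from $p_0$ to $\partial C_j$ in the metric of $f_j$ exceeds $j$; and $f_j$ is $\epsilon_j$-close to $f_{j-1}$, uniformly on $L$ and in the $C^j$ norm on $C_{j-1}$. Each $\epsilon_j$ may be chosen after $f_{j-1}$ and $C_{j-1}$.

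If the $\epsilon_j$ decrease fast enough, the limit $\tilde f$ is continuous on $L$, close to $f_0$, and a complete solution on $L^\circ$. We can also arrange that $2\sum_{i>j}\epsilon_i$ is less than $d(f_j(p),f_j(q))$ for all $p,q\in B$ at distance at least $1/j$. Then $\tilde f$ is injective on $B$.
\end{proof}

\section{Examples}

\subsection{The case $\SU(n)$}
Take $\G=\SU(n)\times\SU(n)$, $n\geq2$, with $\sigma$ exchanging the factors. If $\pi_1(M)$ has finite rank $l$, Theorem \ref{whe} gives a weak homotopy equivalence
$$\mathrm{Harm}(M,\SU(n))\simeq\SU(n)\times\big(\Omega\,\SU(n)\big)^l,$$
whatever the conformal structure of $M$. In particular this space is path connected and simply connected, and its second homotopy group is $\mathbb Z^l$.

\subsection{The case $\SU(2)$}
Here $N=\mathrm{S}^3$. Apply Theorem \ref{complete}, prescribing a dense sequence of values on an infinite closed discrete set. We see that every open Riemann surface has a complete conformal minimal immersion with dense image in $\mathrm{S}^3$. No complete minimal immersion of an open surface in $\mathrm{S}^3$ has finite uniton number. Indeed, it would take values in a two-sphere (see \cite{CP}), and completeness would make it a covering of that sphere.

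\subsection{The case $\R^3$}
In case (C) the discs attached in Proposition \ref{RH} can be taken to be round hemispheres. This gives proper immersions.

\begin{prop}
The interior of every compact bordered Riemann surface $L$ admits a proper conformal immersion of mean curvature one into $\R^3$.
\end{prop}
\begin{proof}
Put $X_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $J=\mathrm{diag}(-i/2,i/2)$, a unit vector of $\R^3$. The $\mathcal U$-factor of $\exp(\zeta\lambda^{-1}X_0)$ is
$$F_\zeta(\lambda)=\frac1{\sqrt{1+|\zeta|^2}}\begin{pmatrix}1&\lambda^{-1}\zeta\\-\lambda\bar\zeta&1\end{pmatrix}=e^{\theta J}F_\zeta(1)e^{-\theta J}.$$
So $\pi(\exp(\zeta\lambda^{-1}X_0))=J-\Ad_{F_\zeta(-i)}J$. For $|\zeta|\leq1$ this describes the hemisphere with pole $0$ of the unit sphere centred at $J$, and $|\zeta|=1$ gives its equator.

Let $f$ be a solution near $L$ with $|f|>j\geq0$ on $\partial L$, and choose a compact set $C\subset L^\circ$ with $|f|>j$ on $L\setminus C^\circ$. Principal circle bundles over $\partial L$ are trivial, so there is a continuous map $a:\partial L\to\SU(2)$ with $\phi\cdot\Ad_aJ=f+f/|f|$. For $\eta=\Ad_{b^{-1}a}(\lambda^{-1}X_0)$, the hemisphere $\pi(\psi(p)\exp(\zeta\eta(p)))$ lies in $\{|x|\geq|f(p)|\}$ and its equator lies in $\{|x|>|f(p)|+1\}$. Proposition \ref{RH} therefore gives a solution $f'$, arbitrarily $C^k$-close to $f$ on $C$, with $|f'|>j$ on $L\setminus C^\circ$ and $|f'|>j+1$ on $\partial L$.

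Start with a solution given by Theorem \ref{runge}, translated so that it omits $0$ on $L$. Repeat the step above with compact sets exhausting $L^\circ$. If the approximations are close enough, the limit is a proper solution on $L^\circ$.
\end{proof}

\end{document}
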